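\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\dd{{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}
\title{From point charges to the relativistic Euler--Maxwell system in the mean-field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the pressureless relativistic Euler--Maxwell system from $N$ identical point charges interacting through their retarded Li\'enard--Wiechert fields, with or without the Lorentz--Dirac self-force. There is no cutoff and no smallness assumption on the fluid. For cold, equidistributed configurations with spacing of order $N^{-1/3}$, we solve the $N$-body problem on a time interval independent of $N$ and show that every charge follows the fluid. If the configuration is locally centrally symmetric, this remains true for as long as the fluid is smooth. Consequently, every smooth solution with compactly supported density is a limit of exact point-charge solutions on each compact interval of its lifespan. The proof rests on a H\"older estimate for discrete retarded singular integrals.
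\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}
\subsection{Background.}
The simplest microscopic model of charged matter consists of $N$ particles of charge and mass $1/N$ obeying Coulomb's law,
\begin{align}
\ddot q_i=\frac1N\sum_{j\ne i}\frac{q_i-q_j}{4\pi|q_i-q_j|^3}.\label{Coulomb}
\end{align}
In the \textit{mean-field limit} $N\to\infty$ one expects the Vlasov--Poisson equation. In three dimensions this has been proved with the force cut off at an $N$-dependent distance \cite{LP,FP}; see \cite{HJ} for weaker singularities and \cite{DJ} for the plane. For monokinetic, or cold, data no cutoff is needed. Duerinckx and Serfaty \cite{Serfaty} derived the pressureless Euler--Poisson system from \eqref{Coulomb}, and Ben-Porat \cite{BP2} extended this to relativistic inertia.

The true interaction is not instantaneous. Let $q$ be a worldline with $\sup|\dot q|<1$. For $x\neq q(t)$, the retarded time $\tau<t$ is defined by $t-\tau=|R|$, where $R=x-q(\tau)$. The electromagnetic field of a unit charge on $q$ is the Li\'enard--Wiechert field
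\begin{align}
F[q](t,x)=\mathsf K(R,\dot q(\tau))+\mathsf L(R,\dot q(\tau))\,\ddot q(\tau)\in\R^3\times\R^3.\label{LW}
\end{align}
Here $\mathsf K(R,v)=(e_1,n\times e_1)$ and $\mathsf L(R,v)a=(e_2,n\times e_2)$, with $n=R/|R|$ and
\begin{align*}
e_1=\frac{(1-|v|^2)(n-v)}{4\pi|R|^2(1-n\cdot v)^3},\qquad e_2=\frac{n\times((n-v)\times a)}{4\pi|R|(1-n\cdot v)^3}.
\end{align*}
Given a solution $F^{\ini}$ of the vacuum Maxwell equations, called the incoming field, put
\begin{align*}
F_N\coloneqq F^{\ini}+\frac1N\sum_{j}F[q_j],\qquad F^{(i)}\coloneqq F^{\ini}+\frac1N\sum_{j\ne i}F[q_j].
\end{align*}
The total field $F_N$ solves Maxwell's equations with $N$ point sources. Let $\gamma(v)=(1-|v|^2)^{-1/2}$, $\gamma_i=\gamma(\dot q_i)$ and
\begin{align*}
\mathsf B(v)(E,B)\coloneqq\gamma(v)^2(I-v\otimes v)(E+v\times B).
\end{align*}
The equations of motion are
\begin{align}\tag{LD}
\gamma_i^3\ddot q_i-\kappa\gamma_i\frac{\dd}{\dd t}\big(\gamma_i^3\ddot q_i\big)=\mathsf B(\dot q_i)F^{(i)}(t,q_i),\qquad \kappa\in\Big\{0,\frac1{6\pi N}\Big\}.\label{LD}
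\end{align}
For $\kappa=0$ this is the Lorentz force law without self-interaction. For $\kappa=1/(6\pi N)$ it is the Lorentz--Dirac equation \cite{Dirac,Spohn}. Indeed, write the latter as $U'=\mathcal FU+\kappa(U''-(U'\cdot U')U)$, where $U$ is the four-velocity, $\mathcal F$ is the field tensor and primes denote derivatives in proper time. Multiplying its spatial part by $\gamma(I-v\otimes v)$ gives \eqref{LD}. Both systems are Lorentz invariant.

The expected mean-field limit of \eqref{LD} is the relativistic Vlasov--Maxwell system. Deriving it from point charges is a long-standing problem \cite{EKR,EK}, and the first obstacle is to solve \eqref{LD} at all. The delays depend on the solution, the forces contain delayed accelerations, and for $\kappa>0$ there are runaway solutions. Driver \cite{Driver} treated two charges on a line for $\kappa=0$, and Deckert and Hartenstein \cite{DH} analysed the singular fronts that arise in the initial value problem. The particle derivations of Vlasov--Maxwell known to us replace the points by extended charges. Golse \cite{Golse} keeps their radius fixed, and Lazarovici \cite{Laz} lets it shrink like $N^{-c}$ with $c<1/12$.

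For cold matter, Vlasov--Maxwell reduces to the \textit{relativistic Euler--Maxwell system}
\begin{align}\tag{EM}
\begin{cases}
\partial_t\rho+\mathrm{div}(\rho u)=0,\\
(\partial_t+u\cdot\nabla)(\gamma(u)u)=E+u\times B,\\
\partial_tE-\mathrm{curl}\,B=-\rho u,\quad \partial_tB+\mathrm{curl}\,E=0,\\
\mathrm{div}\,E=\rho,\quad \mathrm{div}\,B=0.
\end{cases}\label{EM}
\end{align}
This system has recently been derived without regularization from wave mechanics. Salvi \cite{Salvi} obtained it from the Klein--Gordon--Maxwell equations, and Ben-Porat \cite{BP} obtained its Newtonian version from the Maxwell--Schr\"odinger equations when $|u|<1$. In those works the starting point is already a mean-field model with a continuous charge density. Here we start from the point charges themselves.

\subsection{Main results}
We call $(\rho,u,E,B)$ a \textit{regular solution} of \eqref{EM} on $[0,T]$ if $\rho^{\ini}=\rho(0,\cdot)$ is a probability density in $C_c^\infty(\R^3)$ and $(\gamma(u)u,E,B)\in C([0,T];H^k(\R^3))$ for every $k$. We write $F=(E,B)$.

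The data for \eqref{LD} are an incoming field and the past of each worldline. To describe the fluid in the same way, extend $u$ smoothly to $t<0$, with bounded derivatives, with $\sup|u|<1$, and with $u=0$ for $t\le-1$. Any such extension will do. Let $X$ be its flow, so that $\dot X=u(t,X)$ and $X(0,\alpha)=\alpha$, and set
\begin{align}
F^{\ini}\coloneqq F-\int_{\R^3}F[X(\cdot,\alpha)]\,\rho^{\ini}(\alpha)\ \dd\alpha\qquad\text{on }[0,T]\times\R^3.\label{Fin}
\end{align}
The two terms on the right have the same sources, so $F^{\ini}$ is a vacuum solution. It is smooth by Lemma \ref{kernel}.

Put $h\coloneqq N^{-1/3}$. The charges carry labels $x_1,\dots,x_N\in\R^3$. We write $X_i(t)=X(t,x_i)$ and $\mu_N=\frac1N\sum_i\delta_{x_i}$. Fix $D\ge1$ and $\sigma\in(0,1]$, and consider the following hypotheses.
\begin{itemize}
\item[(H1)] \textit{Separation.} $|x_i|\le D$, and $|x_i-x_j|\ge h/D$ for $i\ne j$.
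\item[(H2)] \textit{Equidistribution.} For every Lipschitz function $\varphi$ supported in a ball of radius $s\ge h$,
\begin{align*}
\Big|\int\varphi\ \dd(\mu_N-\rho^{\ini})\Big|\le D\,(h/s)^{\sigma}s^4\|\nabla\varphi\|_\infty.
\end{align*}
\item[(H3)] \textit{Cold past.} On $(-\infty,0]$ the $q_i$ are of class $C^{2,1}$, and
\begin{align*}
|q_i-X_i|+|\dot q_i-\dot X_i|+|\ddot q_i-\ddot X_i|\le\varepsilon_Nh.
\end{align*}
\end{itemize}
Hypothesis (H2) says that density fluctuations at scale $s$ are $O((h/s)^\sigma)$. It requires no order at the scale of the spacing. Such configurations exist with $\sigma=1$ for every $\rho^{\ini}$ and every $N$ (Remark \ref{data}).

A \textit{solution} of \eqref{LD} on $[0,T']$ is a collision-free $C^1$ extension of the past worldlines, with speeds below $1$, which satisfies \eqref{LD} almost everywhere. We require the accelerations to be piecewise Lipschitz on $[0,T']$ if $\kappa=0$, and Lipschitz there if $\kappa>0$. They may jump at $t=0$ and are taken right continuous. When $\kappa>0$, runaway solutions are excluded by the condition
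\begin{align}
\gamma_i^3|\ddot q_i|\le K\quad\text{on }[0,T']\text{ for all }i.\label{norunaway}
\end{align}
Finally, let $f_N=\frac1N\sum_i\delta_{(q_i,\dot q_i)}$ and $f=\rho(t,x)\delta(v-u(t,x))$, and let $\|\cdot\|_{\mathrm{BL}}$ be the bounded Lipschitz norm.

\begin{thm}\label{main}
Assume the following.
\begin{itemize}
\item $(\rho,u,E,B)$ is a regular solution of \eqref{EM} on $[0,T]$, and $F^{\ini}$ is given by \eqref{Fin}.
\item The labels and the past worldlines satisfy \textup{(H1)--(H3)}, and $0<a<\sigma$.
\end{itemize}
There are $T_*\in(0,T]$ and $\varepsilon_*,K_0,C>0$, depending only on the fluid solution, its extension, $D$, $\sigma$ and $a$, such that the following holds whenever $K\ge K_0$, $N\ge N_0(K)$ and $\varepsilon_N\le\varepsilon_*$.

If $\kappa=0$, then \eqref{LD} has a unique solution on $[0,T_*]$. If $\kappa=1/(6\pi N)$, then \eqref{LD} has a solution on $[0,T_*]$ obeying \eqref{norunaway}. The solution in the first case, and every solution obeying \eqref{norunaway} in the second, satisfies
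\begin{align}
|q_i-X_i|+|\dot q_i-\dot X_i|\le CN^{-a/3},\qquad |q_i-q_j|\ge C^{-1}|x_i-x_j|\label{traj}
\end{align}
on $[0,T_*]$ for all $i,j$. Moreover, for $1\le p<3/2$ and $r>0$,
\begin{align}
\sup_{t\in[0,T_*]}\Big(\|f_N(t)-f(t)\|_{\mathrm{BL}}+\|F_N(t)-F(t)\|_{L^p(B_r)}\Big)\le C_{p,r,K}N^{-a/3}.\label{conv}
\end{align}
\end{thm}

To reach the time $T$ we use one more condition.
\begin{itemize}
\item[(S)] \textit{Local central symmetry.} For every odd $\varphi\in C_c^\infty(\R^3)$,
\begin{align*}
\max_i\Big|\sum_j\varphi\Big(\frac{x_j-x_i}h\Big)\Big|\underset{N\to\infty}{\longrightarrow}0.
\end{align*}
\end{itemize}

\begin{thm}\label{long}
In the setting of Theorem \ref{main}, consider a sequence of data which also satisfies \textup{(S)} and $\varepsilon_N\to0$. For large $N$, all the conclusions hold with $T_*=T$.
\end{thm}

\begin{thm}\label{every}
Let $(\rho,u,E,B)$ be any regular solution of \eqref{EM} on $[0,T]$, and make either choice of $\kappa$. For all large cubes $N=n^3$ there are incoming fields $F^{\ini}_N$, converging to $F^{\ini}$ in $C^\infty_{\mathrm{loc}}$, and solutions of \eqref{LD} on $[0,T]$ with these incoming fields, obeying \eqref{norunaway} with $K$ independent of $N$, such that
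\begin{align*}
\sup_{t\in[0,T]}\Big(\|f_N(t)-f(t)\|_{\mathrm{BL}}+\|F_N(t)-F(t)\|_{L^p(B_r)}\Big)\underset{N\to\infty}{\longrightarrow}0
\end{align*}
for all $1\le p<3/2$ and $r>0$.
\end{thm}

We know of no earlier derivation of a continuum model coupled to Maxwell's equations from classical point charges with no cutoff. The range $p<3/2$ is optimal, because $F_N\notin L^{3/2}_{\mathrm{loc}}$.

\begin{rem}
The theorems concern cold matter, and they do not settle the derivation of Vlasov--Maxwell for warm data. Independent random positions violate \textup{(H1)} and are not covered. Without \textup{(S)} we do not know whether one can take $T_*=T$. For $\kappa>0$ we do not claim uniqueness, only that all solutions obeying \eqref{norunaway} have the same limit.
\end{rem}

\subsection{Strategy and key ideas.}
The works \cite{Serfaty,BP2,Salvi,BP} rely on modulated energies. The field of a point charge has infinite energy, and we know of no coercive renormalized energy for \eqref{LD}. We therefore estimate the displacements $y_i=q_i-X_i$ directly and keep track of the minimal distance, as in \cite{HJ,Hauray}.

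For this approach the Coulomb singularity is critical. A nearest neighbour exerts a force of order $N^{-1}h^{-2}=h$, which is as large as the spacing. In addition, the Lipschitz constant of the force in the supremum norm is of order $\log N$. Supremum bounds on $y$ thus cannot keep the charges apart for a time independent of $N$.

Only the \textit{relative} displacement of neighbours needs to be smaller than $h$, however. We measure $y$, $\dot y$ and $\ddot y$ in a H\"older norm of exponent $\theta=1-a$, in label and time, at scales above $h$. The error made by replacing the fluid by points is $O(h^{1-\theta})$ in this norm, and a bound $\|y\|\le c_0h^{1-\theta}$ preserves the separation. The main estimate, Theorem \ref{stability}, controls the retarded force in the same norm with no logarithmic loss. It is a discrete and retarded version of the classical H\"older estimate for singular integrals used in the Lagrangian theory of the Euler equations \cite[Chapter 4]{MB}. Delayed accelerations enter through an integrable kernel and give a Volterra term, as in the field representation of Glassey and Strauss \cite{GS}.

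The estimate closes on a short time interval. Under (S) the discretization error is $o(h^{1-\theta})$, because the field of a uniformly moving charge is odd, and the estimate then closes on $[0,T]$. Goodman, Hou and Lowengrub \cite{GHL} used this cancellation for point vortices on a lattice. Finally, we solve the Lorentz--Dirac equation backwards for the acceleration and apply a fixed point theorem, following the idea of Hale and Stokes \cite{HS} for one charge.

Section \ref{sec2} contains the analysis of the retarded kernel and the stability estimate. The three theorems are proved in Section \ref{sec3}.

\section{Local well-posedness and stability around \eqref{EM}}\label{sec2}
\subsection{Regular solutions}
We begin by recording that regular solutions exist and depend continuously on their data.

\begin{thm}\label{lwp}
Call a datum admissible if $(\gamma(u^{\ini})u^{\ini},E^{\ini},B^{\ini})$ lies in every $H^k$, $\mathrm{div}\,B^{\ini}=0$, and $\mathrm{div}\,E^{\ini}$ is a probability density in $C_c^\infty$. Every admissible datum has a regular solution on some time interval. If that solution exists on $[0,T]$ and a sequence of admissible data converges to the datum in every $H^k$, then the corresponding solutions eventually exist on $[0,T]$ and converge in $C([0,T];H^k)$ for every $k$.
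\end{thm}

\begin{proof}
We use the symmetrization of \cite[\S2.1]{BP}. With $P=\gamma(u)u$, consider
\begin{gather*}
\partial_tP+u\cdot\nabla P=E+u\times B,\\
\partial_tE-\mathrm{curl}\,B+u\,\mathrm{div}\,E=0,\qquad \partial_tB+\mathrm{curl}\,E+u\,\mathrm{div}\,B=0.
\end{gather*}
As computed there, the matrix $(e,b)\mapsto(e+u\times b,\,b-u\times e)$ symmetrizes the last two equations. It is positive definite for every $P$, since $|u|<1$. The first equation is already symmetric. Local existence, persistence of regularity and continuous dependence are thus those of a quasilinear symmetric hyperbolic system \cite{Kato}, \cite[Chapter 2]{Majda}. Both $\mathrm{div}\,B$ and $\rho\coloneqq\mathrm{div}\,E$ solve the continuity equation with velocity $u$, so we recover \eqref{EM}.
\end{proof}

Until the proof of Theorem \ref{every} we work in the setting of Theorem \ref{main}, with
\begin{align*}
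\theta\coloneqq1-a\in(1-\sigma,1).
\end{align*}
Constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ do not depend on $N$, $K$ or $\varepsilon_N$.

\subsection{The retarded kernel}
Fix $\delta>0$ and $L\ge1$ such that, for all $t\le T$,
\begin{align*}
|u|\le1-2\delta,\qquad L^{-1}|\alpha-\beta|\le|X(t,\alpha)-X(t,\beta)|\le L|\alpha-\beta|.
\end{align*}
If $|\dot q|\le1-\delta$, the function $\tau\mapsto\tau+|x-q(\tau)|$ has slope between $\delta$ and $2$. Hence the retarded time satisfies
\begin{align}
\tfrac12|x-q(t)|\le t-\tau\le\delta^{-1}|x-q(t)|,\qquad \delta|\tau(t,x)-\tau(t',x')|\le|t-t'|+|x-x'|.\label{ret}
\end{align}

Let $t\in[0,T]$, $d=|\alpha-\beta|>0$, $|\zeta|\le d/(2L)$ and $|w|\le\delta$. Let $\tau$ and $R$ be the retarded time and vector of the worldline $X(\cdot,\alpha)$, seen from the point $(t,X(t,\beta)+\zeta)$. Define
\begin{align*}
\cL(t,\beta,\alpha;\zeta,w)&\coloneqq\mathsf L(R,\dot X(\tau,\alpha)+w),\\
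\cG(t,\beta,\alpha;\zeta,w)&\coloneqq\mathsf K(R,\dot X(\tau,\alpha)+w)+\cL(t,\beta,\alpha;\zeta,w)\,\ddot X(\tau,\alpha).
\end{align*}
Thus $\cG_0(t,\beta,\alpha)\coloneqq\cG(t,\beta,\alpha;0,0)$ is the field of the fluid particle $\alpha$ at the fluid particle $\beta$. We also need the field of a charge in uniform motion,
\begin{align*}
\mathsf C_v(z)\coloneqq(e,v\times e),\qquad e=\frac{(1-|v|^2)\,z}{4\pi\big((1-|v|^2)|z|^2+(v\cdot z)^2\big)^{3/2}}.
\end{align*}
It is odd and homogeneous of degree $-2$ in $z$.

\begin{lem}\label{kernel}
The following bounds hold uniformly for $d$ in a bounded set.
\begin{itemize}
\item[i.] Every derivative of $\cG$ of order $k$ in $(t,\beta,\alpha,\zeta)$, and of any fixed order in $w$, is $O(d^{-2-k})$. For $\cL$ the bound is $O(d^{-1-k})$.
\item[ii.] With $M=D_\alpha X(t,\beta)$, $v=\dot X(t,\beta)$ and $\xi=\beta-\alpha$,
\begin{align*}
\cG_0(t,\beta,\alpha)=\mathsf C_v(M\xi)+O(d^{-1}),\qquad \partial_\zeta\cG(t,\beta,\alpha;0,0)=(\nabla\mathsf C_v)(M\xi)+O(d^{-2}).
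\end{align*}
\end{itemize}
Furthermore, $F^{\ini}$ is smooth on $[0,T]\times\R^3$.
\end{lem}

\begin{proof}
Write $\alpha=\beta-d\omega$ with $|\omega|=1$, $\zeta=d\hat\zeta$ and $\tau=t-d\lambda$. By \eqref{ret}, $\lambda\approx1$. The vector $\hat R=R/d$ equals
\begin{align*}
\hat R=\hat\zeta+\int_0^1\big(\lambda\dot X+D_\alpha X\,\omega\big)(t-sd\lambda,\beta-sd\omega)\ \dd s.
\end{align*}
This is smooth in $(t,\beta,d,\omega,\hat\zeta,\lambda)$ up to $d=0$, with bounded derivatives. The number $\lambda$ solves $\lambda=|\hat R|$. Since $\partial_\lambda\hat R=\dot X(\tau,\alpha)$, we have $\partial_\lambda(\lambda-|\hat R|)\ge2\delta$. By the implicit function theorem, $\lambda$ is a smooth function of $(t,\beta,d,\omega,\hat\zeta)$ with bounded derivatives. The homogeneity of $\mathsf K$ and $\mathsf L$ now gives
\begin{align*}
\cG=d^{-2}\hat\cG(t,\beta,d,\omega,\hat\zeta,w),\qquad \cL=d^{-1}\hat\cL(t,\beta,d,\omega,\hat\zeta,w),
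\end{align*}
where $\hat\cG$ and $\hat\cL$ are smooth up to $d=0$ and are bounded together with their derivatives. This proves i.

At $d=0$ we have $\hat R=z+\lambda v$ with $z=\hat\zeta+M\omega$. Then $n-v=z/\lambda$ and $\lambda^2(1-n\cdot v)^2=(1-|v|^2)|z|^2+(v\cdot z)^2$. Hence $\hat\cG=\mathsf C_v(\hat\zeta+M\omega)$ at $d=0$, $w=0$. A first order expansion of $\hat\cG$ and $\partial_{\hat\zeta}\hat\cG$ in $d$ gives ii.

At $x=X(t,\beta)$, the integral in \eqref{Fin} equals
\begin{align}
\int_0^\infty\int_{\mathbb S^2}\hat\cG(t,\beta,s,\omega,0,0)\,\rho^{\ini}(\beta-s\omega)\ \dd\omega\ \dd s,\label{polar}
\end{align}
which is smooth in $(t,\beta)$.
\end{proof}

\subsection{H\"older norms and the discretization error}
For a family $g=(g_i)_{i\le N}$ of functions on a time interval $J$, set
\begin{align*}
\|g\|_J\coloneqq\sup_{i,\ t\in J}|g_i(t)|+\sup_{i,j,\ t,t'\in J}\frac{|g_i(t)-g_j(t')|}{(h+|t-t'|+|x_i-x_j|)^\theta}.
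\end{align*}
The definition gives
\begin{align}
\|g\tilde g\|_J\le\|g\|_J\|\tilde g\|_J,\qquad \|g\|_J\le3h^{-\theta}\sup|g|.\label{norm1}
\end{align}
If $\Theta$ is smooth and bounded with bounded derivatives, and $\|g\|_J\le1$, then
\begin{align}
\|\Theta(t,x_i,g_i)\|_J\lesssim1,\qquad \|\Theta(t,x_i,g_i)-\Theta(t,x_i,0)\|_J\lesssim\|g\|_J.\label{norm2}
\end{align}

By (H1), a ball of radius $s\gtrsim h$ has $\mu_N$-measure $O(s^3)$. Put $d_{ij}=|x_i-x_j|$. Summing over dyadic shells, we get for $h\le s\lesssim1$
\begin{align}
\frac1N\sum_{j:\,0<d_{ij}\le s}d_{ij}^{-k}\lesssim s^{3-k}\ \ (k<3),\qquad
\frac1N\sum_{j:\,d_{ij}>s}d_{ij}^{-k}\lesssim\begin{cases}s^{3-k}&(k>3),\\ \log(2+1/s)&(k=3).\end{cases}\label{sums}
\end{align}
Also by (H1), the sum in (S) has a bounded number of nonzero terms. The convergence in (S) is therefore uniform over any family of odd test functions which has a common compact support and is precompact in the supremum norm.

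The error made by sampling the fluid at the labels is
\begin{align*}
\cR_i(t)\coloneqq\frac1N\sum_{j\ne i}\cG_0(t,x_i,x_j)-\int_{\R^3}\cG_0(t,x_i,\alpha)\rho^{\ini}(\alpha)\ \dd\alpha.
\end{align*}

\begin{lem}\label{residual}
We have $\|\cR\|_{[0,T]}\lesssim h^{1-\theta}$. Under \textup{(S)}, $\|\cR\|_{[0,T]}=o(h^{1-\theta})$. In both cases, for all $i$, $t\in[0,T]$ and $s\ge h$,
\begin{align}
\Big|\frac1N\sum_{j:\,d_{ij}>s}\partial_\zeta\cG(t,x_i,x_j;0,0)\Big|\lesssim1.\label{T1}
\end{align}
\end{lem}

\begin{proof}
\textbf{Step 1. Large scales.} Let $\chi$ be smooth and radial, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Put $\psi_d(\xi)=\chi(\xi/d)-\chi(2\xi/d)$. For $A\ge1$ we have $1=\chi(\xi/(Ah))+\sum_d\psi_d(\xi)$, where $d$ runs over $2^kAh$, $k\ge1$. Accordingly,
\begin{gather*}
\cR_i(t)=\cR^{\mathrm{near}}_i(t)+\sum_d\cR^d(t,x_i),\\
\cR^d(t,\beta)\coloneqq\int\psi_d(\beta-\alpha)\cG_0(t,\beta,\alpha)\ \dd(\mu_N-\rho^{\ini})(\alpha).
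\end{gather*}
For bounded $\beta$ only $d\lesssim1$ contributes. By (H2) and Lemma \ref{kernel},
\begin{align}
|\cR^d|+d\,|\nabla_{t,\beta}\cR^d|\lesssim h^\sigma d^{1-\sigma}.\label{Rd}
\end{align}
So the family $\cR^d(t,x_i)$ has norm $O(h^\sigma d^{1-\sigma-\theta})$. As $\theta>1-\sigma$, these norms sum to $O(A^{1-\sigma-\theta}h^{1-\theta})$.

\textbf{Step 2. Small scales.} For $A=1$, both the sum and the integral in $\cR^{\mathrm{near}}$ are $O(h)$. The first claim follows from \eqref{norm1}.

Now assume (S) and fix $A$. In $\cR^{\mathrm{near}}_i$, replace $\cG_0$ by $\mathsf C_v(M\xi)$ and $\rho^{\ini}(\alpha)$ by $\rho^{\ini}(x_i)$. The error is $O(A^2h^2)$. The integral then vanishes by oddness, and the sum becomes
\begin{align*}
h\sum_j\varphi\Big(\frac{x_i-x_j}h\Big),\qquad \varphi(z)=\chi(z/A)\big(1-\chi(2Dz)\big)\mathsf C_v(Mz).
\end{align*}
As $t$ and $i$ vary, these $\varphi$ form a precompact family of odd functions with common support. Hence $\sup|\cR^{\mathrm{near}}|=o(h)$, and $\limsup_Nh^{\theta-1}\|\cR\|_{[0,T]}\lesssim A^{1-\sigma-\theta}$. Let $A\to\infty$.

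\textbf{Step 3. The bound \eqref{T1}.} Replacing the sharp cutoff by $1-\chi(\xi/s)$ costs $O(1)$. Decompose dyadically and use (H2): replacing $\mu_N$ by $\rho^{\ini}$ costs $O(\sum_{d\ge s}(h/d)^\sigma)=O(1)$. By Lemma \ref{kernel}, the remaining integral is
\begin{align*}
\rho^{\ini}(x_i)\int_{|\xi|\le r_0}\big(1-\chi(\xi/s)\big)(\nabla\mathsf C_v)(M\xi)\ \dd\xi+O(1)
\end{align*}
for a fixed large $r_0$. The entries of $(\nabla\mathsf C_v)(M\xi)$ are linear combinations of first derivatives of $\xi\mapsto\mathsf C_v(M\xi)$, which is homogeneous of degree $-2$. By the divergence theorem they integrate to zero over every annulus centred at the origin. So the last integral vanishes.
\end{proof}

\subsection{The stability estimate}
Let $q_i$ be any $C^1$ extensions of the past worldlines with bounded, piecewise continuous accelerations. They need not solve \eqref{LD}. Put $y_i=q_i-X_i$ and, for $t\ge0$,
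\begin{align*}
\cY(t)\coloneqq\|y\|_{(-\infty,t]}+\|\dot y\|_{(-\infty,t]},\qquad \cA(t)\coloneqq\|\ddot y\|_{(-\infty,0)}+\|\ddot y\|_{[0,t]}.
\end{align*}
For $t<0$ put $\cA(t)=\|\ddot y\|_{(-\infty,0)}$. Both functions are nondecreasing, and $\cA$ does not measure the jump of $\ddot y$ at $t=0$. By (H3) and \eqref{norm1},
\begin{align}
\cY(0)+\|\ddot y\|_{(-\infty,0)}\lesssim\varepsilon_Nh^{1-\theta}.\label{past}
\end{align}

\begin{thm}\label{stability}
There is $c_0>0$ with the following property. If $t_1\in[0,T]$ and $\cY(t_1)\le c_0h^{1-\theta}$, then on $(-\infty,t_1]$
\begin{align}
|\dot q_i|\le1-\delta,\qquad \frac{d_{ij}}{2L}\le|q_i-q_j|\le2Ld_{ij},\label{sep}
\end{align}
and
\begin{align}
\big\|F^{(i)}(t,q_i)-F(t,X_i)\big\|_{[0,t_1]}\lesssim\|\cR\|_{[0,T]}+\cY(t_1)+\varepsilon_Nh^{1-\theta}+\int_0^{t_1}\cA(t)\ \dd t.\label{stab}
\end{align}
\end{thm}

\begin{proof}
Write $\cY=\cY(t_1)$ and $\cI=\varepsilon_Nh^{1-\theta}+\int_0^{t_1}\cA$. For fixed $c>0$, monotonicity gives $d\,\cA(t_1-cd)\le\frac2c\int_{t_1-cd}^{t_1-cd/2}\cA$. Using \eqref{past} and summing over dyadic shells, we obtain
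\begin{align}
d\,\cA(t_1-cd)\lesssim\cI\ \ (0<d\lesssim1),\qquad \frac1N\sum_{j\ne i}d_{ij}^{-2}\cA(t_1-cd_{ij})\lesssim\cI.\label{volt}
\end{align}

\textbf{Step 1. A formula for the force.} Since $h\le Dd_{ij}$, we have $|y_i(t)-y_j(t)|\le c_0(1+D)d_{ij}$. This gives \eqref{sep} for small $c_0$.

Fix $t\in[0,t_1]$ and $j\ne i$. Let $d=d_{ij}$, and let $\tau$ be the retarded time of $q_j$ seen from $(t,q_i(t))$. By \eqref{ret} and \eqref{sep}, $d/(4L)\le t-\tau\lesssim d$. Put
\begin{align*}
\zeta=y_i(t)-y_j(\tau),\qquad w=\dot y_j(\tau),\qquad m=\ddot y_j(\tau).
\end{align*}
With $c=1/(8L)$ we have
\begin{align}
|\zeta|\lesssim\cY d^\theta\lesssim c_0d,\qquad |w|\le\cY,\qquad |m|\le\cA(t_1-cd).\label{sizes}
\end{align}
Take $c_0$ so small that $|\zeta|\le d/(8L)$ and $|w|\le\delta$. Since $q_i(t)-q_j(\tau)=X_i(t)+\zeta-X_j(\tau)$, the time $\tau$ is also the retarded time in the definition of $\cG$ and $\cL$. Hence
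\begin{align*}
\Psi_{ij}(t)&\coloneqq F[q_j](t,q_i(t))-\cG_0(t,x_i,x_j)\\
&=H_j(t,x_i;\zeta,w)+\cL(t,x_i,x_j;\zeta,w)\,m,
\end{align*}
where $H_j(t,\beta;\zeta,w)\coloneqq\cG(t,\beta,x_j;\zeta,w)-\cG(t,\beta,x_j;0,0)$. By \eqref{Fin},
\begin{align*}
F^{(i)}(t,q_i)-F(t,X_i)=\big(F^{\ini}(t,q_i)-F^{\ini}(t,X_i)\big)+\cR_i+\Psi_i,\qquad \Psi_i\coloneqq\frac1N\sum_{j\ne i}\Psi_{ij}.
\end{align*}
The first term has norm $O(\cY)$ by \eqref{norm2}. It remains to prove $\|\Psi\|_{[0,t_1]}\lesssim\cY+\cI$.

\textbf{Step 2. The supremum and the nearby charges.} Lemma \ref{kernel} and \eqref{sizes} give
\begin{align}
|\Psi_{ij}(t)|\lesssim\cY d^{\theta-3}+d^{-1}\cA(t_1-cd).\label{Psi}
\end{align}
By \eqref{sums} and \eqref{volt}, $\sup|\Psi_i|\lesssim\cY+\cI$.

Now take $t,t'\in[0,t_1]$ and indices $i,i'$, and put $s=h+|t-t'|+d_{ii'}$. We must show that
\begin{align}
|\Psi_i(t)-\Psi_{i'}(t')|\lesssim s^\theta(\cY+\cI),\label{goal}
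\end{align}
and we may assume $s\le1$. Let $A\ge2$ be a large constant, fixed in Step 4. The indices $j$ with $d_{ij}\le As$ also have $d_{i'j}\le(A+1)s$. By \eqref{Psi}, \eqref{sums} and \eqref{volt}, they contribute $O(s^\theta\cY+s\cI)$ to each of $\Psi_i(t)$ and $\Psi_{i'}(t')$.

From now on let $d=d_{ij}>As$, and let $\tau',\zeta',w',m'$ be the quantities of Step 1 for $(t',i',j)$. They also satisfy \eqref{sizes}. Every $\beta$ on the segment $[x_i,x_{i'}]$ has $|\beta-x_j|\ge d/2$, while $|\zeta|,|\zeta'|\le d/(4L)$. So Lemma \ref{kernel} applies along all the segments used below. By \eqref{ret} and \eqref{sep},
\begin{align}
|\tau-\tau'|\lesssim s,\qquad\text{and hence}\qquad |\zeta-\zeta'|+|w-w'|\lesssim\cY s^\theta.\label{diffs}
\end{align}

\textbf{Step 3. Distant charges: positions and velocities.} First,
\begin{align*}
|H_j(t,x_i;\zeta',w')-H_j(t',x_{i'};\zeta',w')|\lesssim s\big(d^{-4}|\zeta'|+d^{-3}|w'|\big)\lesssim s\,\cY d^{\theta-4}.
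\end{align*}
By \eqref{sums}, these terms contribute $O(s^\theta\cY)$. Next, Taylor's formula, \eqref{sizes} and \eqref{diffs} give
\begin{align*}
H_j(t,x_i;\zeta,w)-H_j(t,x_i;\zeta',w')&=\partial_\zeta\cG(t,x_i,x_j;0,0)(\zeta-\zeta')\\
&\quad+O\big((\cY d^{\theta-4}+d^{-2})\,\cY s^\theta\big).
\end{align*}
The remainder contributes $O((\cY s^{\theta-1}+1)\cY s^\theta)$. This is $O(s^\theta\cY)$, because $s\ge h$ and $\cY\le c_0h^{1-\theta}$. In the main term, write
\begin{align*}
\zeta-\zeta'=\big(y_i(t)-y_{i'}(t')\big)-\big(y_j(\tau)-y_j(\tau')\big).
\end{align*}
The first bracket does not depend on $j$, so by \eqref{T1} it contributes $O(s^\theta\cY)$. The second bracket is at most $|\tau-\tau'|\sup|\dot y_j|\lesssim s\cY$. By \eqref{sums} it contributes $O(s\log(2+1/s)\cY)=O(s^\theta\cY)$.

\textbf{Step 4. Distant charges: accelerations.} Let $\cL$ and $\cL'$ be the two values of the kernel. By Lemma \ref{kernel} and \eqref{diffs},
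\begin{align*}
|\cL-\cL'|\lesssim d^{-2}(s+|\zeta-\zeta'|)+d^{-1}|w-w'|\lesssim d^{-2}s^\theta.
\end{align*}
If $\tau$ and $\tau'$ are both negative or both nonnegative, then $|m-m'|\lesssim s^\theta\cA(t_1-cd)$. In that case $|\cL m-\cL'm'|\lesssim s^\theta d^{-2}\cA(t_1-cd)$, and by \eqref{volt} these indices contribute $O(s^\theta\cI)$.

For the other indices, $|\tau|\le|\tau-\tau'|\lesssim s\le d/A$. Since $t-\tau\approx d$, a large enough $A$ gives $t\approx d\gtrsim s$. The identity $|q_i(t)-q_j(\tau)|=t-\tau$ shows that $q_j(0)$ lies within $O(s)$ of the sphere of radius $t$ about $q_i(t)$. By \eqref{sep} at time $0$, there are $O(Nst^2)$ such indices. Each has $|\cL m|+|\cL'm'|\lesssim t^{-1}\cA(t_1-c't)$ for a fixed $c'>0$. Their total contribution is $O(st\,\cA(t_1-c't))$, which is $O(s\cI)$ by \eqref{volt}. This proves \eqref{goal}.
\end{proof}

\section{The mean-field limit: Proofs of the main theorems}\label{sec3}
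We first bound $\cY$ in terms of $\cA$. The function
\begin{align*}
\cV(t)\coloneqq\int_0^t s^{-\theta}\cA(t-s)\ \dd s
\end{align*}
is nondecreasing, and $\int_0^t\cA\le T^\theta\cV(t)$.

\begin{lem}\label{integrate}
For $t\in[0,T]$ we have $\cY(t)\lesssim\varepsilon_Nh^{1-\theta}+\cV(t)$. Moreover, for $0\le t\le t'\le T$,
\begin{align}
\cY(t')\le\cY(t)+3h^{-\theta}(t'-t)\Big(\sup_{[t,t']}|\dot y|+\sup_{[t,t']}|\ddot y|\Big).\label{freeze}
\end{align}
In particular $\cY$ is continuous.
\end{lem}

\begin{proof}
For $0\le t_1\le t_2\le t$,
\begin{align*}
\dot y_i(t_1)-\dot y_j(t_2)=\dot y_i(0)-\dot y_j(0)+\int_0^{t_1}(\ddot y_i-\ddot y_j)-\int_{t_1}^{t_2}\ddot y_j.
\end{align*}
The first integral is bounded by $(h+d_{ij})^\theta\int_0^t\cA$, and the second by $(t_2-t_1)^\theta\cV(t_2)$. Times of opposite signs are compared through time $0$, and $\sup|\dot y|\le\cY(0)+\int_0^t\cA$. With \eqref{past}, this bounds $\|\dot y\|_{(-\infty,t]}$. One more integration bounds $\|y\|_{(-\infty,t]}$.

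For \eqref{freeze}, freeze $y$ and $\dot y$ after time $t$. This does not increase their norms. Then apply \eqref{norm1} to the difference between the true and the frozen functions.
\end{proof}

Let $\ell=0$ if $\kappa=0$, and $\ell=h^2$ if $\kappa>0$. For $K\ge1$ put
\begin{gather*}
\eta\coloneqq\|\cR\|_{[0,T]}+\varepsilon_Nh^{1-\theta}+Kh^{2-\theta},\\
g_i\coloneqq\mathsf B(\dot q_i)F^{(i)}(t,q_i),\qquad \bar g_i\coloneqq\mathsf B(\dot X_i)F(t,X_i).
\end{gather*}
By \eqref{EM}, $\bar g_i=\gamma(\dot X_i)^3\ddot X_i$ on $[0,T]$. Equation \eqref{LD} says that $b_i=\gamma_i^3\ddot q_i$ solves the linear equation
\begin{align}
b_i-\kappa\gamma_i\dot b_i=g_i.\label{linear}
\end{align}

\begin{lem}\label{key}
There is $C_1$ such that the following holds for $N\ge N_0(K)$. Let the worldlines be defined up to time $t+\ell\le T$, where $t\ge0$ and $\cY(t)\le\frac12c_0h^{1-\theta}$. If $\kappa>0$, assume also that $|\ddot q_i|\le K$ on $[0,t+\ell]$.
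\begin{itemize}
\item[i.] We have $\cY(t+\ell)\le c_0h^{1-\theta}$ and $\|g-\bar g\|_{[0,t+\ell]}\le C_1(\eta+\cV(t))$.
\item[ii.] Let $b$ solve \eqref{linear} on $[0,t+\ell]$, with $|b_i|\le K$ if $\kappa>0$. Then
\begin{align*}
\|\ddot y\|_{(-\infty,0)}+\big\|\gamma_i^{-3}b_i-\ddot X_i\big\|_{[0,t]}\le C_1(\eta+\cV(t)).
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
If $\kappa>0$, then \eqref{freeze} and \eqref{norm1} give
\begin{align}
\cY(t+\ell)-\cY(t)+\int_t^{t+\ell}\cA\lesssim Kh^{2-\theta}.\label{layer}
\end{align}
(We may assume $\varepsilon_N\le1$.) For large $N$ we can therefore apply Theorem \ref{stability} with $t_1=t+\ell$. Part i follows from \eqref{stab}, \eqref{norm1}, \eqref{norm2} and Lemma \ref{integrate}.

If $\kappa=0$, then $b=g$. If $\kappa>0$ and $t'\in[0,t]$, we solve \eqref{linear} backwards from $t'+\ell$:
\begin{align}
b_i(t')=\int_{t'}^{t'+\ell}\frac{e^{-\phi(s)}}{\kappa\gamma_i(s)}\,g_i(s)\ \dd s+e^{-\phi(t'+\ell)}b_i(t'+\ell),\qquad \phi(s)=\int_{t'}^s\frac{1}{\kappa\gamma_i}.\label{average}
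\end{align}
The weights are nonnegative and have total mass $1$. Since $\kappa\gamma_i\lesssim h^3$, we have $\phi(t'+\ell)\gtrsim1/h$. On $[t',t'+\ell]$ the oscillation of $\bar g_i$ is $O(h^2)$, and that of $g_i-\bar g_i$ is at most $(2h)^\theta\|g-\bar g\|_{[0,t+\ell]}$. Hence
\begin{align*}
|b_i(t')-g_i(t')|\lesssim h^\theta\|g-\bar g\|_{[0,t+\ell]}+Kh^2.
\end{align*}
By \eqref{norm1} and part i, $\|b-\bar g\|_{[0,t]}\lesssim\eta+\cV(t)$ for both values of $\kappa$. Now write
\begin{align*}
\gamma_i^{-3}b_i-\ddot X_i=\gamma_i^{-3}(b_i-\bar g_i)+\big(\gamma(\dot q_i)^{-3}-\gamma(\dot X_i)^{-3}\big)\bar g_i,
\end{align*}
and use \eqref{norm2}, \eqref{past} and Lemma \ref{integrate}.
\end{proof}

\noindent\textbf{Proof of Theorems \ref{main} and \ref{long}.}

\textbf{The time interval.} Choose $\Lambda>0$ with $C_1\int_0^\infty s^{-\theta}e^{-\Lambda s}\,\dd s=\frac12$. Suppose that
\begin{align}
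\cA(t)\le2C_1\eta e^{\Lambda t}\qquad\text{for }t\in[0,t_0].\label{Abound}
\end{align}
Then $\cV(t)\le\eta e^{\Lambda t}$ on $[0,t_0]$, and also $\cV(t)\lesssim\eta t^{1-\theta}$. By Lemma \ref{integrate} there is $C_2$ with $\cY(t_0)\le C_2(\varepsilon_Nh^{1-\theta}+\eta t_0^{1-\theta})$. We work on an interval $[0,T']\subset[0,T]$ such that
\begin{align}
C_2\big(\varepsilon_Nh^{1-\theta}+\eta\,T'^{\,1-\theta}\big)\le\tfrac14c_0h^{1-\theta}.\label{small}
\end{align}
By Lemma \ref{residual}, $\eta\le C_3h^{1-\theta}$ whenever $\varepsilon_N\le1$ and $Kh\le1$. So \eqref{small} holds for $T'=T_*$ and $\varepsilon_N\le\varepsilon_*$, if $T_*$ and $\varepsilon_*$ are small. In the setting of Theorem \ref{long} we have $\eta=o(h^{1-\theta})$, and \eqref{small} holds with $T'=T$ for large $N$. The rest of the proof is the same for both theorems.

\textbf{The a priori estimate.} Consider a solution on $[0,T'']$ with $\ell<T''\le T'$, obeying \eqref{norunaway} if $\kappa>0$. Let $t_0$ be the largest time in $[0,T''-\ell]$ with $\cY(t_0)\le\frac12c_0h^{1-\theta}$. Lemma \ref{key} with $b_i=\gamma_i^3\ddot q_i$ gives $\cA\le C_1(\eta+\cV)$ on $[0,t_0]$. The finite number $S=\sup_{[0,t_0]}e^{-\Lambda t}\cA(t)$ therefore satisfies $S\le C_1\eta+S/2$, which is \eqref{Abound}. Then $\cY(t_0)\le\frac14c_0h^{1-\theta}$ by \eqref{small}, and continuity forces $t_0=T''-\ell$. Using Lemma \ref{key} and \eqref{layer} on the last interval of length $\ell$, we conclude that
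\begin{align}
\cY(T'')\le c_0h^{1-\theta},\qquad \int_0^{T''}\cA\lesssim h^{1-\theta}.\label{apriori}
\end{align}
Since $h^{1-\theta}=N^{-a/3}$, this and \eqref{sep} prove \eqref{traj}.

\textbf{Existence and uniqueness for $\kappa=0$.} We use the method of steps. Suppose that the solution is known up to a time $t_0\in[0,T')$. By \eqref{apriori} and \eqref{sep}, the charges are then at least $h_0=h/(2LD)$ apart. For $t\le t_0+h_0/4$ and $|x-q_i(t_0)|\le h_0/4$, the retarded times of all the other charges are less than $t_0$. In this region $F^{(i)}$ is thus a known bounded field. It is Lipschitz in each of the pieces cut out by finitely many forward light cones, namely those issuing from the earlier jumps of the accelerations.

Each $q_i$ now solves an ordinary differential equation. Its momentum stays bounded, so its speed stays below $1$. Retarded times increase strictly along such a curve, so it crosses each cone at most once, and transversally. The Cauchy--Lipschitz theorem, applied between crossings, gives a unique continuation with piecewise Lipschitz acceleration. The step $h_0/4$ does not depend on $t_0$, so we reach $T'$.

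\textbf{Existence for $\kappa>0$.} Let $K_0=1+\sup\gamma(\dot X)^3|\ddot X|$, and take $K=K_0$. We describe the worldlines by $\ddot y\in C([0,T'];\R^{3N})$, integrating from the given positions and velocities at $t=0$. Let $\mathcal K$ be the set of those $\ddot y$ for which $|\ddot q_i|\le K_0$ on $[0,T']$ and \eqref{Abound} holds with $t_0=T'-\ell$. This set is closed, bounded and convex. It contains $0$, provided $C_1$ was taken large enough in view of \eqref{past}.

For $\ddot y\in\mathcal K$ we have $\cY(T'-\ell)\le\frac14c_0h^{1-\theta}$ by \eqref{small}. By part i of Lemma \ref{key}, $g$ is well defined on $[0,T']$, and $|g_i|\le K_0$ for large $N$. Let $b$ solve \eqref{linear} with $b(T')=0$, and define
\begin{align*}
\mathcal T(\ddot y)_i\coloneqq\gamma_i^{-3}b_i-\ddot X_i.
\end{align*}
Formula \eqref{average}, with $T'$ in place of $t'+\ell$, shows that $|b_i|\le K_0$. Part ii of Lemma \ref{key} and the bound $\cV(t)\le\eta e^{\Lambda t}$ then show that $\mathcal T$ maps $\mathcal K$ into itself.

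For fixed $N$ the functions $\mathcal T(\ddot y)$ are uniformly Lipschitz, because $|\dot b_i|\le2K_0/\kappa$. So $\mathcal T(\mathcal K)$ is precompact. The map is also continuous. Indeed, if the $\ddot y$ converge uniformly, then so do the positions, the velocities and the retarded times. The $g_i$ then converge boundedly, except at the finitely many times when a limiting retarded time equals $0$, and so the $b_i$ converge uniformly. Schauder's theorem provides a fixed point. For it, $b_i=\gamma_i^3\ddot q_i$, so it solves \eqref{LD} and obeys \eqref{norunaway}.

\textbf{The convergence \eqref{conv}.} The measure $f(t)$ is the image of $\rho^{\ini}$ under the Lipschitz map $\alpha\mapsto(X,\dot X)(t,\alpha)$. By (H2) with $s\approx1$, the image of $\mu_N$ is within $O(h^\sigma)$ of it in the bounded Lipschitz norm. Together with \eqref{traj}, this bounds $f_N-f$.

For the fields, fix $t\in[0,T']$ and $x\in B_r$ off the charges; constants may now depend on $r$ and $K$. Let $q_i(t)$ be a charge nearest to $x$, and define $\beta$ by $X(t,\beta)=x-y_i(t)$. For $j\ne i$ we have $|q_i-q_j|\le2|x-q_j|$ and $|y_i-y_j|\lesssim c_0|q_i-q_j|$ at time $t$. As $c_0$ is small, it follows that
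\begin{align*}
|\beta-x_j|\approx|x-q_j(t)|\gtrsim d_{ij}\gtrsim h.
\end{align*}
Step 1 of the proof of Theorem \ref{stability}, and the bound \eqref{Psi}, therefore hold with $(\beta,x)$ in place of $(x_i,q_i(t))$ and with $d=|\beta-x_j|$. Summing over $j$ and using \eqref{apriori}, we get
\begin{align*}
\Big|\frac1N\sum_{j\ne i}\big(F[q_j](t,x)-\cG_0(t,\beta,x_j)\big)\Big|\lesssim h^{1-\theta}.
\end{align*}
By \eqref{Rd}, the sum $\frac1N\sum_{j\ne i}\cG_0(t,\beta,x_j)$ differs from $\int\cG_0(t,\beta,\alpha)\rho^{\ini}(\alpha)\,\dd\alpha$ by $O(h^\sigma)$. Here the scales below $h$ and the omitted index $i$ contribute only $O(h)$. Finally, we use \eqref{Fin} at $X(t,\beta)$, the bound $|y_i|\lesssim h^{1-\theta}$, and \eqref{LW} for the charge $i$. This yields
\begin{align*}
|F_N(t,x)-F(t,x)|\lesssim h^{1-\theta}+\frac{h^3}{\min_i|x-q_i(t)|^2}.
\end{align*}
The last term is at most $h$ outside the $N$ balls $B(q_i(t),h)$. For $p<3/2$, its $p$-th power has integral $O(Nh^{3+p})=O(h^p)$ over these balls. This proves \eqref{conv}. \qed

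\medskip
\noindent\textbf{Proof of Theorem \ref{every}.}
We construct labels satisfying (H1), (H2) and (S) for a dense set of densities. Let $Q=(-r_1,r_1)^3$ contain the support of $\rho^{\ini}$. Let $\varrho_1\in C_c^\infty(\R)$ be a probability density which is positive exactly on $(-r_1,r_1)$, and put $\varrho=\varrho_1^{\otimes3}$.

\textbf{Step 1. The product density.} Let $N=n^3$, so that $h=1/n$. Define $z_1<\dots<z_n$ by $\int_{-\infty}^{z_k}\varrho_1=(k-\frac12)h$, and take the grid $\{z_1,\dots,z_n\}^3$ as labels. Since $z_{k+1}-z_k\ge h/\|\varrho_1\|_\infty$, (H1) holds.

Put $\nu=h\sum_k\delta_{z_k}$. Then $\nu-\varrho_1=W'$ with $|W|\le h/2$, and
\begin{align*}
\nu^{\otimes3}-\varrho=W'\otimes\nu\otimes\nu+\varrho_1\otimes W'\otimes\nu+\varrho_1\otimes\varrho_1\otimes W'.
\end{align*}
Both $\nu$ and $\varrho_1$ give mass $O(s)$ to intervals of length $s\ge h$. Integrating by parts in each term gives (H2) for $\varrho$, with $\sigma=1$.

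To check (S), let $\varphi$ be odd and supported in $B_A$, and argue in each coordinate. If $\varrho_1(z_k)\le1/(2A)$, then for small $h$ no other $z_l$ lies within $Ah$ of $z_k$. Otherwise, for small $h$ the points $z_{k+l}$ with $|l|\le A\|\varrho_1\|_\infty$ all exist, and
\begin{align*}
\frac{z_{k+l}-z_k}h=\frac l{\varrho_1(z_k)}+O_A(h).
\end{align*}
The remaining points are farther than $Ah$ from $z_k$. So, up to $O_\varphi(h)$, the sum in (S) is the sum of $\varphi$ over a centrally symmetric set, which is zero.

\textbf{Step 2. Deformations.} Let $Y$ be a smooth diffeomorphism of $\R^3$ equal to the identity outside a compact set. The image of the grid under $Y$ satisfies (H1) and (H2) for the density $Y_\#\varrho$, with a new constant $D$. It also satisfies (S). Indeed,
\begin{align*}
\varphi\Big(\frac{Y(x_j)-Y(x_i)}h\Big)=\varphi\Big(DY(x_i)\frac{x_j-x_i}h\Big)+O(h)
\end{align*}
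for the boundedly many $j$ that contribute. The functions $z\mapsto\varphi(DY(x_i)z)$ are odd and form a precompact family with a common compact support.

\textbf{Step 3. Density.} Choose $\chi_\epsilon\in C_c^\infty(Q;[0,1])$, equal to $1$ at distance at least $\epsilon$ from $\partial Q$, with $|\nabla^k\chi_\epsilon|\le C_k\epsilon^{-k}$. Set
\begin{align*}
\rho^{\ini}_\epsilon\coloneqq c_\epsilon\rho^{\ini}+\big(1-(1-\epsilon)\chi_\epsilon\big)\varrho,\qquad c_\epsilon\coloneqq(1-\epsilon)\int\chi_\epsilon\varrho.
\end{align*}
This is a probability density, positive in $Q$ and equal to $\varrho$ near $\partial Q$. Since $\varrho$ vanishes to infinite order on $\partial Q$, we have $\rho^{\ini}_\epsilon\to\rho^{\ini}$ in $C_c^\infty$.

The difference $\rho^{\ini}_\epsilon-\varrho$ has mean zero and compact support in $Q$, so it equals $-\mathrm{div}\,Z$ for some $Z\in C_c^\infty(Q;\R^3)$. As in Moser's argument \cite{Moser}, let $Y$ be the time-one flow of the field $Z/((1-s)\varrho+s\rho^{\ini}_\epsilon)$, $0\le s\le1$. Then $Y_\#\varrho=\rho^{\ini}_\epsilon$. By Step 2, $\rho^{\ini}_\epsilon$ admits labels satisfying (H1), (H2) and (S).

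\textbf{Step 4. Conclusion.} Keep the initial velocity and magnetic field, and add $\nabla\Delta^{-1}(\rho^{\ini}_\epsilon-\rho^{\ini})$ to the initial electric field. These data are admissible and converge to the original ones in every $H^k$. By Theorem \ref{lwp}, for small $\epsilon$ they have regular solutions on $[0,T]$, which converge to $(\rho,u,E,B)$ with all derivatives.

Extend the difference of the velocities to $t<0$ by a continuous linear extension operator \cite{Seeley}, cut off for $t\le-1$. The flows then converge with all derivatives. By \eqref{polar}, the incoming fields converge in $C^\infty_{\mathrm{loc}}$, and the constants $K_0$ stay bounded. For each $\epsilon$, apply Theorem \ref{long} with $\varepsilon_N=0$. Letting $\epsilon=\epsilon(N)$ tend to $0$ slowly enough completes the proof. \qed

\begin{rem}\label{data}
We check that Theorem \ref{main} has admissible data for every $\rho^{\ini}$ and every $N$. Cover the support of $\rho^{\ini}$ by a block of cubes $Q_1,\dots,Q_M$ of side $h$ and centres $o_k$, ordered so that consecutive cubes share a face. Put
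\begin{align*}
S_k=N\int_{Q_1\cup\dots\cup Q_k}\rho^{\ini},\qquad n_k=\lfloor S_k\rfloor-\lfloor S_{k-1}\rfloor.
\end{align*}
Then $\sum_kn_k=N$ and $0\le n_k\le\|\rho^{\ini}\|_\infty+1$. Place $n_k$ labels anywhere in $Q_k$, subject only to \textup{(H1)}, which is possible for large $D$.

Let $\varphi$ be as in \textup{(H2)}. Replacing $\varphi$ by $\varphi(o_k)$ on $Q_k$ changes $\int\varphi\,\dd(\mu_N-\rho^{\ini})$ by $O(hs^3\|\nabla\varphi\|_\infty)$. After summation by parts, what remains is
\begin{align*}
\frac1N\sum_{k<M}\big(\varphi(o_k)-\varphi(o_{k+1})\big)\big(\lfloor S_k\rfloor-S_k\big)=O(hs^3\|\nabla\varphi\|_\infty).
\end{align*}
So \textup{(H2)} holds with $\sigma=1$. Taking $q_i=X_i$ for $t\le0$ gives \textup{(H3)}. For these data the rate in Theorem \ref{main} is $N^{-a/3}$ for every $a<1$.
\end{rem}

\end{document}
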